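\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{model}[theorem]{Model}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\BG}{\mathsf{BG}}
\newcommand{\PC}{\mathsf{PC}}
\newcommand{\one}{\mathbf 1}

\title{Tight Reductions from Planted Clique\\ to Finding a Planted Vector in a Subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
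A vector $v\in\RR^N$ is hidden among $n-1$ Gaussian vectors by a random change of basis. Mao and Wein found the threshold at which spectral and low-degree methods stop finding a $\rho N$-sparse $v$, and conjectured that no efficient algorithm does better. We determine the threshold for \emph{all} polynomial-time algorithms in two ranges of parameters.

(1) Suppose that the entries of $v$ match $k-1$ Gaussian moments and are blurred by noise of variance $\sigma^2\ge n^{k/(2k+2)}$. Under the hypergraphic planted clique conjecture, efficient detection has threshold $N=n^{k/2}\sigma^{2k}$, up to a factor $n^{o(1)}$. For a Bernoulli--Gaussian vector with $\rho\sigma^2\ge n^{2/5}$, the critical condition is $n\rho\sigma^4\ll\sqrt N$, so the spectral method is optimal. At higher noise the problem is computationally equivalent to tensor PCA.

(2) For a noiseless Bernoulli--Gaussian vector, Mao and Wein left the critical condition open when $n>N$. For $N^{1+\delta}\le n\le N^2$, the ordinary planted clique conjecture implies that the sufficient condition $\rho\sqrt n\ll1$ cannot be relaxed by any polynomial factor.

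Both reductions run Langevin dynamics for the planted distribution without knowing the planted vector. The noiseless conjecture for $n\le N$ remains open.
\end{abstract}

\section{Introduction}

How many coordinates does an efficient algorithm need in order to find a non-Gaussian vector hidden in a random subspace? The expected answer is governed by the first moment in which the vector differs from a Gaussian one. If this moment has order $k$ and the difference has size $\epsilon$, the threshold should be $N\approx n^{k/2}/\epsilon^2$. For a sparse vector, $k=4$ and $\epsilon\approx1/\rho$, which gives the condition $n\rho\ll\sqrt N$ of Mao and Wein \cite{MW}. The evidence for this prediction has come from lower bounds against restricted classes of algorithms. We prove it for all efficient algorithms, under a standard conjecture, when the signal is polynomially small. To our knowledge, this is the first reduction that gives the exponent $k/2$ for this problem for any $k\ge3$.

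\subsection{Models}

We use the Gaussian basis model of \cite{MW}, scaled so that entries have unit variance. Write $\gamma=\cN(0,1)$.

\begin{model}[Gaussian basis]\label{mod}
Let $\nu$ be a law on $\RR$. Draw $v\sim\nu^{\otimes N}$, vectors $g_2,\dots,g_n\sim\cN(0,I_N)$, and a uniformly random orthogonal matrix $O\in\RR^{n\times n}$, all independent. The observation is $Y=[v\;g_2\cdots g_n]\,O$.
\end{model}

Let $u$ be the first row of $O$, so that $v=Yu$. Given $u$, the rows $y_i$ of $Y$ are independent. Each has law $\nu$ along $u$ and is standard Gaussian on $u^\perp$. In this form the model is called non-Gaussian component analysis (NGCA). We sometimes let row $i$ have its own known law $\nu_i$.

\begin{definition}
The Bernoulli--Gaussian law is $\BG(\rho)=(1-\rho)\delta_0+\rho\,\cN(0,1/\rho)$. The \emph{$\sigma$-noisy version} of the law of a variable $\xi$ is the law of $(\xi+\sigma z)/\sqrt{1+\sigma^2}$, where $z\sim\gamma$ is independent of $\xi$.
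\end{definition}

Up to scaling, the noisy version arises by adding $\cN(0,\sigma^2)$ noise to every entry of $Y$. This is the noisy model in \cite[Section 1.3]{MW}.

\subsection{Problems and Main Results}

\begin{problem}[Detection and estimation]\label{prob}
Let $\cP$ be the law of $Y$ in Model~\ref{mod}, and let $\cQ$ be the law of a standard Gaussian $N\times n$ matrix. Detection asks for a test between $\cP$ and $\cQ$. Estimation asks for a unit vector $\hat v$ correlated with $v$ under $\cP$.
\end{problem}

We call the problem \emph{hard} if two statements hold. First, every polynomial-time test $\psi$ has $\cP(\psi=1)-\cQ(\psi=1)\to0$. Second, every polynomial-time estimator has $\langle\hat v,v\rangle/\|v\|\to0$ in probability. Our assumption is the following \cite{ZX,LZ}.

\begin{conjecture}[$\PC_s$]
Fix $s\ge2$ and $\eta\in(0,1/2)$. Consider a uniformly random $s$-uniform hypergraph on $m$ vertices, with or without a clique planted on a random set of $\lfloor m^{1/2-\eta}\rfloor$ vertices. No polynomial-time test distinguishes the two cases with total error at most $1/3$ for infinitely many $m$.
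\end{conjecture}

The ordinary planted clique conjecture is $\PC_2$. The hypergraphic planted clique conjecture, written $\PC_\infty$, asserts $\PC_s$ for every constant $s$.

\begin{theorem}[Informal statement of main results]
Up to factors $n^{o(1)}$, the following thresholds are optimal among polynomial-time algorithms.
\begin{itemize}
\item Under $\PC_\infty$: $N\approx n^{k/2}\sigma^{2k}$ for the $\sigma$-noisy version of any bounded law that first differs from $\gamma$ in its $k$th moment, when $\sigma^2\ge n^{k/(2k+2)}$.
\item Under $\PC_\infty$: $n\rho\sigma^4\approx\sqrt N$ for the $\sigma$-noisy version of $\BG(\rho)$, when $\rho\sigma^2\ge n^{2/5}$.
\item Under $\PC_2$: $\rho\sqrt n\approx1$ for $\BG(\rho)$ without noise, when $N^{1+\delta}\le n\le N^{2-\delta}$.
\end{itemize}
\end{theorem}

The conjecture of \cite{MW} itself concerns $\sigma=0$ and $n\le N$, and we do not prove it. For $n\le N$ our reduction needs the fourth cumulant of $\nu$ to be below $n^{-1/2}$. The source of this restriction is explained next.

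\subsection{Sampling without the Planted Vector}

Suppose that we hold $T=\mu+W$, where $\mu$ is an unknown spike and $W$ is Gaussian noise. We want a sample from a density proportional to $e^{F(Y)-\|Y\|^2/2}$, where $F$ is linear in $\mu$. One step of Langevin dynamics needs only $\nabla F(Y)$ plus Gaussian noise. Since $\nabla F(Y)=J(Y)\mu$ for a known matrix $J(Y)$, the vector $J(Y)T$ supplies the gradient together with part of the noise. We add the rest of the noise ourselves.

Splitting $T$ into independent copies, one for each step, simulates the dynamics exactly. Small steps cost nothing extra, because the signal used depends only on the total time and on $\|J\|$. So we never need to prove a central limit theorem in total variation.

For NGCA, $\mu$ is a multiple of $u^{\otimes k}$ and $\|J\|^2$ is proportional to $N+n^{k-1}$. The term $N$ gives the tight threshold. The term $n^{k-1}$ is what restricts us to weak signals.

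\subsection{Organization}

Section~\ref{sec:related} reviews earlier work. Section~\ref{sec:ngca} states the results for $n\le N$, and Section~\ref{sec:wide} those for $n>N$. Upper bounds are proved in Section~\ref{sec:upper} and lower bounds in Section~\ref{sec:lower}. The appendices contain the remaining proofs and the tools that we quote.

\subsection{Notation}

The sizes $n$ and $N$ tend to infinity, and each is bounded by a fixed power of the other. Constants $C,c>0$ may depend on all fixed parameters. The symbols $\tilde O$ and $\ll$ hide powers of $\log n$. Two laws are \emph{close} if their total variation distance is $o(1)$. For matrices, $\|\cdot\|$ is the operator norm.

Algorithms are randomized and may use exact real arithmetic, including eigendecompositions and Gaussian sampling. Because the parameters are arbitrary sequences, algorithms may receive polynomial advice, both in $\PC_s$ and in our conclusions.

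Let $h_j$ be the Hermite polynomials, orthonormal in $L^2(\gamma)$, so that $h_j'=\sqrt j\,h_{j-1}$. The symmetric Hermite tensors $H_j(y)\in(\RR^n)^{\otimes j}$ are defined by
\begin{equation}\label{eq:gen}
e^{\langle y,w\rangle-\|w\|^2/2}=\sum_{j\ge0}\langle H_j(y),w^{\otimes j}\rangle/\sqrt{j!}.
\end{equation}
For a unit vector $u$ we have $\langle H_j(y),u^{\otimes j}\rangle=h_j(\langle y,u\rangle)$. For standard Gaussian $y$, the matrix $\EE H_j(y)H_j(y)^\top$ is the projection onto symmetric tensors. Let $\Phi_j(Y)$ be the $N\times n^j$ matrix with rows $H_j(y_i)$. Throughout, $R=\log n$.

\section{Related Work}\label{sec:related}

\subsubsection*{Planted Sparse Vector and NGCA}
The spectral method is due to Hopkins, Schramm, Shi and Steurer \cite{HSSS}. Mao and Wein \cite{MW} gave its sharp analysis and a matching low-degree bound, and Dudeja and Hsu \cite{DH} treated general $k$. Lower bounds are also known for statistical queries \cite{DKS} and for sum-of-squares \cite{GJJPR,DKPP}. Such bounds can miss efficient algorithms. Lattice reduction finds discrete planted vectors \cite{DK,ZSWB}, and low-degree predictions fail for some instances of robust subspace recovery \cite{JV}. This is one reason to look for reductions.

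\subsubsection*{Hardness from Lattice Problems}
Continuous learning with errors \cite{BRST,GVV} gives hardness of NGCA for certain nearly periodic mixtures with a growing number of components. Those results allow a strong signal. They do not locate a threshold $n^{k/2}$ at a fixed order $k$. The absence of reductions for other laws is pointed out in \cite{DKPP}.

\subsubsection*{Reductions from Planted Clique}
Reductions to sparse PCA begin with Berthet and Rigollet \cite{BR}; see also \cite{BBH,BB19}. In the spiked covariance model the planted column carries its own Gaussian noise, which is absent in Section~\ref{sec:wide}. Brennan and Bresler \cite{BB20} reduce a partite form of hypergraphic planted clique to tensor PCA, and Bresler and Harbuzova \cite{BH} reduce noisy XOR to it. We borrow three devices from this literature: turning edges into Gaussians \cite{MaWu,BBH}, Gaussian cloning \cite{BBH}, and guessing clique vertices to fill in the diagonals of a tensor \cite{BB20}.

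\subsubsection*{Langevin Dynamics}
Counting the noise in a gradient estimate as part of the injected noise is familiar from stochastic gradient sampling \cite{WT,CFG}. We use this idea to build average-case reductions. The convergence bound that we need is due to Vempala and Wibisono \cite{VW}. The converse reduction in Theorem~\ref{thm:equiv} follows the classical passage from regression to white noise \cite{BL}.

\section{Thresholds for Non-Gaussian Component Analysis}\label{sec:ngca}

In this section $n\le N$.

\subsection{General Planted Laws}

We first record the algorithmic benchmark, a standard moment test (compare \cite{DH}).

\begin{proposition}\label{prop:test}
Fix $k$. Suppose that $\|d\nu/d\gamma\|_{L^2(\gamma)}\le2$, and let $a_k=\EE_\nu h_k$. If $Na_k^2/n^{k/2}\to\infty$, then a polynomial-time test has vanishing error.
\end{proposition}

For a polynomial $V$, let $\nu_V$ be the law proportional to $e^{V(x)}\one\{|x|\le R\}\,\gamma(dx)$.

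\begin{theorem}\label{thm:tilt}
Fix $s\ge2$ and $\delta>0$, and assume $\PC_s$. Let row $i$ have law $\nu_{V_i}$, where $V_i=\sum_{j=1}^sc_{ij}h_j$. Suppose that each coefficient satisfies
\begin{equation}\label{eq:cond}
(N+n^{j-1})\,c_{ij}^2\le n^{j/2-\delta}\qquad\text{or}\qquad Nc_{ij}^2\le n^{-\delta}.
\end{equation}
Then Problem~\ref{prob} is hard.
\end{theorem}

For example, take $V=\epsilon h_k$ with $k\ge3$ and $n^{-C}\le\epsilon\le n^{-(k-2)/4-\delta}$. Then $a_k=(1+o(1))\epsilon$, and the two results place the threshold at $N=n^{k/2+o(1)}/\epsilon^2$. The next theorem applies to laws described by their moments.

\begin{theorem}\label{thm:general}
Assume $\PC_\infty$. Fix $k\ge2$, $b\in(0,1/2]$ and $\delta>0$, and put $j_*=k+k/(2b)$. Suppose that
\[
\frac{d\nu}{d\gamma}=1+\sum_{j\ge k}a_jh_j,\qquad |a_j|\le r\theta^j,
\]
where
\begin{equation}\label{eq:weak}
0<r\le1,\qquad 0<\theta\le n^{-b/2},\qquad r^2n^{(1/2-b)j_*}\le n^{1-\delta}.
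\end{equation}
If $Nr^2\theta^{2k}\le n^{k/2-\delta}$, then Problem~\ref{prob} is hard. The same holds if the rows have different laws obeying these bounds.
\end{theorem}

\subsection{Application to Special Planted Vectors}

\begin{corollary}[Sparse vectors]\label{cor:bg}
Let $\nu$ be the $\sigma$-noisy version of $\BG(\rho)$, with $\rho\le1-c$. Suppose that $\rho\sigma^2\ge n^{2/5}$. Alternatively, suppose that $\rho\sigma^2\ge n^b$ and $\rho\le n^{-1/(2b)}$ for some fixed $b\in(0,1/2]$.
\begin{enumerate}
\item If $n\rho\sigma^4\ll\sqrt N$, then the spectral method of \cite{HSSS,MW} detects $v$ and estimates it consistently.
\item If $n\rho\sigma^4\ge n^\delta\sqrt N$ for a fixed $\delta>0$, then Problem~\ref{prob} is hard under $\PC_\infty$.
\end{enumerate}
\end{corollary}

\begin{corollary}[Bounded laws]\label{cor:fixed}
Fix a compactly supported law that first differs from $\gamma$ in its $k$th moment, where $k\ge2$. Let $\nu$ be its $\sigma$-noisy version, with $\sigma^2\ge n^{k/(2k+2)}$. Detection is possible in polynomial time if $N/(n^{k/2}\sigma^{2k})\to\infty$. Under $\PC_\infty$, the problem is hard if $N\le n^{k/2-\delta}\sigma^{2k}$ for a fixed $\delta>0$.
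\end{corollary}

The Rademacher law has $k=4$ and gives a mixture of two Gaussians with unknown covariance. Gaussian quadrature with $q$ nodes has $k=2q$ and gives the mixtures of \cite{DKS}, here with overlapping components. Thus the sample exponent for these mixtures of $q$ Gaussians is exactly $q$.

Allowing the rows to have different laws also covers single-index models. The number $k$ below is the generative exponent of \cite{DPLB}.

\begin{corollary}[Single-index models]\label{cor:index}
Fix a measurable function $f$ on $\RR$ with finitely many values. Let $k$ be the least $j\ge1$ such that $\EE_{x\sim\gamma}[h_j(x)\mid f(x)]\not\equiv0$, and suppose that $k\ge2$. We observe standard Gaussian vectors $y_1,\dots,y_N$ with labels
\[
f\big((\langle y_i,u\rangle+\sigma z_i)/\sqrt{1+\sigma^2}\big),\qquad \sigma^2\ge n^{k/(2k+2)},
\]
where the $z_i\sim\gamma$ are independent. Testing this model against independent labels with the same marginal has the threshold stated in Corollary~\ref{cor:fixed}.
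\end{corollary}

\subsection{Equivalence with Tensor PCA}

In order-$k$ tensor PCA one observes $\lambda u^{\otimes k}+W$, or $W$ alone, where $W$ has independent standard Gaussian entries. When a single moment carries the signal, there are reductions in both directions.

\begin{theorem}\label{thm:equiv}
Fix $k\ge2$ and $\delta>0$. Let $N\ge n^{k+\delta}$ and $d\nu/d\gamma=1+\epsilon h_k+g_1$, where $N(\epsilon^4+\|g_1\|_{L^2(\gamma)}^2)\to0$. There are polynomial-time maps
\begin{enumerate}
\item from tensor PCA with $\lambda=|\epsilon|\sqrt N\log^Cn$ to Model~\ref{mod}, and
\item from Model~\ref{mod} to tensor PCA with $\lambda=|\epsilon|\sqrt N/(6\log n)$.
\end{enumerate}
Up to $o(1)$ in total variation, each sends null to null and planted to planted with the same $u$.
\end{theorem}

This applies, with $k=4$, to noisy Bernoulli--Gaussian vectors near their threshold once $\rho\sigma^2\ge n^{1+\delta}$. In that range, beating the spectral method by a polynomial factor is equivalent to beating the threshold $\lambda\approx n$ of order-four tensor PCA by a polynomial factor.

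\section{The Noiseless Model with $n>N$}\label{sec:wide}

When $n>N$, the columns of $Y$ span $\RR^N$, but $Y$ still carries information about $v$. Mao and Wein observe that thresholding succeeds for $\rho\ll1/\sqrt n$, and they leave the critical condition in this regime open \cite[Section 1.2]{MW}.

\begin{theorem}\label{thm:wide}
Fix $\delta\in(0,1/2)$. Let $\nu=\BG(\rho)$ and $N^{1+\delta}\le n\le N^2$.
\begin{enumerate}
\item If $1/N\ll\rho\ll1/\sqrt n$, then thresholding the entries of $YY^\top-nI$ detects $v$ and estimates it consistently.
\item If $n^{-1/2+\delta}\le\rho\le n^{1/2-\delta}/N$, then Problem~\ref{prob} is hard under $\PC_2$.
\end{enumerate}
\end{theorem}

If $n=N^a$ with $a\in(1,2)$, the interval in the second part is nonempty for every sufficiently small $\delta$. So hardness begins immediately above $\rho=1/\sqrt n$ on the polynomial scale. The planted vector produced by the reduction has exact zeros.

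\section{Proofs of Upper Bounds}\label{sec:upper}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
Average $H_k(y_i)$ over each half of the rows, and let $Z$ be the inner product of the two averages. Given $u$, we have $\EE H_k(y_i)=a_ku^{\otimes k}$. By Cauchy--Schwarz and Gaussian hypercontractivity, $\EE\langle H_k(y_i),B\rangle^2\le C\|B\|_F^2$ for every tensor $B$. Hence
\[
\EE Z=a_k^2,\qquad \operatorname{Var}Z\le C(a_k^2/N+n^k/N^2)=o(a_k^4).
\]
Under $\cQ$ the mean is zero and the same variance bound holds. The test compares $Z$ with $a_k^2/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bg}, part 1]
Let $M=\frac1N\sum_i(\|y_i\|^2-n+1)y_iy_i^\top-3I$. We use the rank-one approximation of \cite[Section 5.1]{MW}. In our scaling it says that if $\|v\|_\infty=\tilde O(1)$ and $\|v\|^2=N+\tilde O(\sqrt N)$, then with high probability
\[
\big\|M-(\|v\|_4^4/N-3)\,uu^\top\big\|=\tilde O(n/\sqrt N).
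\]
Both conditions hold with high probability, because $\rho\sigma^2\ge1$ makes $\nu$ uniformly subgaussian. For the same reason,
\[
\frac{\|v\|_4^4}N-3=\frac{3(1-\rho)}{\rho(1+\sigma^2)^2}+\tilde O(N^{-1/2}).
\]
This dominates the error term when $n\rho\sigma^4\ll\sqrt N$. Under $\cQ$, the same bounds with $\nu=\gamma$ give $\|M\|=\tilde O(n/\sqrt N)$, so $\|M\|$ solves detection. By Davis--Kahan, the leading eigenvector $\hat u$ is within $o(1)$ of $\pm u$. Since $\|Y\|=O(\sqrt N)$, the vector $Y\hat u$ is within $o(\sqrt N)$ of $\pm v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wide}, part 1]
With high probability, every entry of $YY^\top-nI-vv^\top$ has absolute value at most $t=\sqrt n\log^2n$. Also $v$ has at most $2\rho N$ nonzero entries, and $\|v\|^2=(1+o(1))N$. Form $\hat M$ from $YY^\top-nI$ by setting to zero all entries of absolute value at most $2t$. Then $\|\hat M-vv^\top\|_F\le6\rho Nt=o(N)$, so the leading eigenvector of $\hat M$ is consistent. Under $\cQ$, we have $\hat M=0$ with high probability.
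\end{proof}

\section{Proofs of Lower Bounds}\label{sec:lower}

\subsection{Langevin Dynamics Driven by a Spiked Instance}

We will repeatedly use one identity. If $T\sim\cN(\mu,I)$, $\|A\|\le1$, and $G$ is an independent standard Gaussian vector, then
\begin{equation}\label{eq:linear}
AT+(I-AA^\top)^{1/2}G\sim\cN(A\mu,I).
\end{equation}
In particular, $T$ can be turned into $M$ independent samples from $\cN(\mu/\sqrt M,I)$.

Let $d\to\infty$, and set $h=d^{-2}$ and $M=\lceil h^{-1}\log^2d\rceil$. For $F:\RR^d\to\RR$, the \emph{ideal chain} is
\begin{equation}\label{eq:ideal}
X_{t+1}=(1-h)X_t+h\nabla F(X_t)+\sqrt{2h}\,G_t,\qquad 0\le t<M,
\end{equation}
where $X_0,G_0,G_1,\dots$ are independent standard Gaussian vectors.

\begin{lemma}\label{lem:langevin}
Let $J(x)$, for $x\in\RR^d$, be a $d\times p$ matrix computable in polynomial time. There is a polynomial-time map, depending only on $J$, that acts as follows on an input $T\sim\cN(\mu,I_p)$.
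\begin{enumerate}
\item If $\mu=0$, the output is close to $\cN(0,I_d)$.
\item Let $F$ be smooth, with $|F|\le d^C$ and $\|\nabla^2F\|\le1/2$ everywhere. Suppose that with probability $1-o(1)$, every state of the ideal chain satisfies
\begin{equation}\label{eq:good}
\|J(X_t)\|\le1/\log d\qquad\text{and}\qquad J(X_t)\mu=\nabla F(X_t).
\end{equation}
Then the output is close to the law $\pi_F$ with density proportional to $e^{F(x)-\|x\|^2/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $T$ into independent copies $T_t\sim\cN(\mu/\sqrt M,I)$, and draw $Y_0\sim\cN(0,I_d)$. At step $t$, let $A_t=\sqrt{hM/2}\,J(Y_t)$ if $\|J(Y_t)\|\le1/\log d$, and let $A_t=0$ otherwise. In both cases $\|A_t\|\le1$. Apply \eqref{eq:linear} to $A_t$ and $T_t$ to obtain $Z_t$, and set
\[
Y_{t+1}=(1-h)Y_t+\sqrt{2h}\,Z_t.
\]
The output is $Y_M$.

Since $T_t$ is independent of the past, the vectors $G_t=Z_t-A_t\mu/\sqrt M$ are independent and standard Gaussian. Drive \eqref{eq:ideal} with these vectors, starting from $X_0=Y_0$. As long as \eqref{eq:good} holds, induction gives $X_t=Y_t$, because $\sqrt{2h}\,A_t\mu/\sqrt M=hJ(Y_t)\mu$. Thus $Y_M=X_M$ with probability $1-o(1)$.

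The potential $\|x\|^2/2-F(x)$ has Hessian between $\frac12I$ and $\frac32I$. Moreover, $\mathrm{KL}(X_0\,\|\,\pi_F)\le2\sup|F|$. Lemma~\ref{lem:ula} gives
\[
\mathrm{KL}(X_M\,\|\,\pi_F)\le2d^Ce^{-(\log^2d)/2}+36/d=o(1),
\]
and Pinsker's inequality proves the second claim. If $\mu=0$, then $Y_t$ is the ideal chain for $F=0$, whatever the matrices $A_t$ are. This proves the first claim.
\end{proof}

\subsection{From Cliques to Spiked Tensors}

For $S\subseteq[m]$, let $\cT_S$ be the joint law of
\[
T^{(j)}=(\log m)^{-3}\,\one_S^{\otimes j}+W^{(j)},\qquad j=1,\dots,s,
\]
where all entries of the noise tensors are independent and standard Gaussian. Put
\[
K=\lfloor(m+s-1)^{1/2-\eta}\rfloor-s+1=(1+o(1))\,m^{1/2-\eta}.
\]

\begin{lemma}\label{lem:clique}
Assume $\PC_s$. Let $\cQ$ and $\cP=\EE_w\cP_w$ be laws on inputs of size polynomial in $m$, where $w$ is a random vector. Suppose that we have an efficiently samplable random matrix $A$, a set $B$ of polynomial size, and polynomial-time maps $\mathcal R_{A,\beta}$ for $\beta\in B$, with the following properties.
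\begin{enumerate}
\item[(a)] Uniformly in $A$ and $\beta$, the law $\mathcal R_{A,\beta}(\cT_\emptyset)$ is close to $\cQ$.
\item[(b)] Uniformly over sets $S$ of size $K$, the law of $A\one_S$ is close to that of $w$. Moreover, with probability $1-o(1)$ over $A$, we have $\|A\one_S\|>m^c\|A\|$, and $\mathcal R_{A,\beta}(\cT_S)$ is close to $\cP_{A\one_S}$ for some $\beta\in B$.
\end{enumerate}
Then testing $\cP$ against $\cQ$ and estimating $w$ are both hard.
\end{lemma}

\begin{proof}
\emph{Producing the tensors.} Take a hypergraph on $m+s-1$ vertices and guess $s-1$ clique vertices. Identify the other vertices with $[m]$. For each nonempty $I\subseteq[m]$ with $|I|\le s$, read the hyperedge formed by $I$ and the first $s-|I|$ guessed vertices. These hyperedges are distinct. Suppose that the guess is correct and that $S$ is the rest of the clique. Then the bit for $I$ equals $1$ if $I\subseteq S$, and the other bits are independent and fair. Under the null the same description holds with $S=\emptyset$, for every guess.

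Let $\varphi_a$ be the density of $\cN(a,1)$, with $a=1/\log m$. Replace a bit $1$ by a sample from $\varphi_a$, and a bit $0$ by a sample from the density proportional to $(2\varphi_0-\varphi_a)_+$. The negative part of $2\varphi_0-\varphi_a$ lies in $\{x>(\log2)/a\}$ and has mass $m^{-\omega(1)}$. So a fair bit becomes $\cN(0,1)$ up to that error.

Only $O(1)$ tensor entries have $I$ as their set of indices. By \eqref{eq:linear}, we can therefore produce $\lceil2\log^3m\rceil$ independent samples from $\cT_S$, with total error $m^{-\omega(1)}$. It now suffices to build a test that accepts such samples with probability $m^{-\omega(1)}$ when $S=\emptyset$, and with probability $1-o(1)$ when $|S|=K$. Running it on every guess would contradict $\PC_s$.

\emph{Detection.} Suppose that a test $\psi$ has $\cP(\psi=1)\ge q+c_0$ infinitely often, where $q=\cQ(\psi=1)$ and $c_0>0$ is fixed. Draw $\lceil\log m\rceil$ independent matrices $A$, and give each of them $\lceil\log^2m\rceil$ fresh samples. For every $A$ and $\beta$, compute the fraction of its samples accepted by $\psi\circ\mathcal R_{A,\beta}$. Accept if some fraction exceeds $q+c_0/4$.

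If $S=\emptyset$, then (a) and Hoeffding's inequality bound the acceptance probability by $m^{-\omega(1)}$. If $|S|=K$, then each $A$ has probability at least $c_0/2-o(1)$ of satisfying both (b) and $\cP_{A\one_S}(\psi=1)\ge q+c_0/2$. Hence we accept with probability $1-o(1)$.

\emph{Estimation.} Suppose instead that, infinitely often, a unit vector $\hat w$ satisfies $|\langle\hat w,w\rangle|\ge c_0\|w\|$ with probability at least $c_0$. Draw the matrices $A$ as before. For every $A$ and $\beta$, compute $\hat w$ from one sample and take $T^{(1)}$ from a second sample. Accept if $|\hat w^\top AT^{(1)}|>\|A\|\log m$ for some pair. Given $\hat w$ and $A$, the variable $\hat w^\top AT^{(1)}$ is Gaussian, with variance at most $\|A\|^2$ and mean $\langle\hat w,A\one_S\rangle/\log^3m$. Both required bounds follow, the second from (b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tilt}}

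The main step converts spiked tensors into samples.

\begin{proposition}\label{prop:samples}
Let $n\le N$, and fix $s$ and $c>0$. There is a constant $C_s$ for which the following holds. Let $V_i=\sum_{j=1}^sc_{ij}h_j$, where
\[
|c_{ij}|\le n^{-c},\qquad c_{ij}^2(N+n^{j-1})\log^{C_s}n\le\lambda_j^2.
\]
Then a polynomial-time map sends $(\lambda_ju^{\otimes j}+W^{(j)})_{j\le s}$ to a law close to that of Model~\ref{mod} with row laws $\nu_{V_i}$, conditioned on $u$. This holds uniformly over unit vectors $u$. The map sends pure noise to a law close to $\cQ$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:langevin} with $d=Nn$ and $\mu=(\lambda_ju^{\otimes j})_{j\le s}$. Orders with $\lambda_j=0$ are omitted.

\emph{The potential.} Fix a smooth function $\chi$ that equals $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. Define
\[
\bar V_i(x)=V_i(x)\chi(x/R),\qquad F(Y)=\sum_{i=1}^N\bar V_i(\langle y_i,u\rangle).
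\]
The functions $\bar V_i$ and their first two derivatives are uniformly $\tilde O(n^{-c})$. Hence $|F|\le N$ and $\|\nabla^2F\|\le1/2$. Under $\pi_F$ the rows are independent and standard Gaussian on $u^\perp$. Along $u$, row $i$ has law proportional to $e^{\bar V_i}\gamma$, which is within $n^{-\omega(1)}$ of $\nu_{V_i}$. So $\pi_F$ is close to the target.

\emph{The gradient.} View an order-$j$ tensor $B^{(j)}$ as an $n^{j-1}\times n$ matrix, and set
\[
J(Y)\,(B^{(j)})_{j\le s}=\sum_{j=1}^s\frac{\sqrt j}{\lambda_j}\operatorname{diag}(c_{1j},\dots,c_{Nj})\,\Phi_{j-1}(Y)\,B^{(j)}.
\]
This operator does not involve $u$. Row $i$ of $J(Y)\mu$ is
\[
\sum_jc_{ij}\sqrt j\,h_{j-1}(\langle y_i,u\rangle)\,u=V_i'(\langle y_i,u\rangle)\,u.
\]
Thus $J(Y)\mu=\nabla F(Y)$ whenever $\|Yu\|_\infty\le R$. For $C_s$ large, both parts of \eqref{eq:good} therefore follow from
\begin{equation}\label{eq:features}
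\|X_tu\|_\infty\le R,\qquad\|\Phi_l(X_t)\|^2\le C(N+n^l)\log^{2s}n\quad(0\le l<s).
\end{equation}

\emph{Control along the chain.} First let $X$ be a standard Gaussian matrix. Outside an event of probability $n^{-\omega(1)}$, all entries of $X$ and of $Xu$ are at most $R-1$ in absolute value. A row with such entries has $\|H_l(x_i)\|^2\le Cn^lR^{2l}$. Apply Lemma~\ref{lem:chernoff} to the rows truncated in this way, using $\EE H_lH_l^\top\preceq I$. It gives the second bound in \eqref{eq:features} for $X$, again with failure probability $n^{-\omega(1)}$.

Now write the ideal chain as $X_t=X_t^0+\Delta_tu^\top$, where $X_t^0$ is the chain with the same noise and $F=0$. Then $\Delta_0=0$ and
\[
\|\Delta_{t+1}\|_\infty\le(1-h)\|\Delta_t\|_\infty+h\max_i\sup|\bar V_i'|,
\]
so $\|\Delta_t\|_\infty\le1$ for all $t$. The entries of $X_t^0$ are independent centered Gaussians with a common variance in $[1,1+h]$. Its density with respect to the standard Gaussian has second moment at most $(1-h^2)^{-d/2}\le2$. By Cauchy--Schwarz and a union bound, the estimates for $X$ hold for all $X_t^0$ at once with probability $1-o(1)$.

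This gives $\|X_tu\|_\infty\le R$. Finally, \eqref{eq:gen} implies
\[
H_l(x+\Delta u)=\sum_{a=0}^l\frac{\sqrt{l!}}{\sqrt{a!}\,(l-a)!}\,\Delta^{l-a}\operatorname{Sym}\big(H_a(x)\otimes u^{\otimes(l-a)}\big).
\]
Tensoring with $u$, symmetrizing, and multiplying rows by numbers in $[-1,1]$ do not increase the operator norm. Hence $\|\Phi_l(X_t)\|\le C\max_{a\le l}\|\Phi_a(X_t^0)\|$, which proves \eqref{eq:features}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tilt}]
Delete every coefficient with $Nc_{ij}^2\le n^{-\delta}$. This changes each row density by a factor $1+\tilde O(n^{-\delta/2}/\sqrt N)$. The total Kullback--Leibler divergence is thus $\tilde O(n^{-\delta})$, and the two models are close. Every remaining coefficient satisfies the first condition in \eqref{eq:cond}. Since $N\ge n$, it also satisfies $c_{ij}^2\le n^{-\delta}$.

Apply Lemma~\ref{lem:clique} with $m=n$, $\eta=\min(\delta,1)/(2s)$ and $w=u$. Take $A=O/\sqrt K$ for a uniformly random orthogonal matrix $O$; no parameter $\beta$ is needed. Then $u=A\one_S$ is uniform on the sphere, and $\|u\|=\sqrt K\|A\|$. Rotating the tensors by $O$ gives spikes $\lambda_ju^{\otimes j}$ with
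\[
\lambda_j^2=K^j/\log^6n\ge n^{j/2-2\delta/3}.
\]
Proposition~\ref{prop:samples} supplies the map $\mathcal R$. So detection and estimation of $u$ are hard.

With high probability, $\|v\|\ge\sqrt N/2$ and $\|Y\|=O(\sqrt N)$. Since $\langle Y^\top\hat v,u\rangle=\langle\hat v,v\rangle$, an estimator correlated with $v$ would give one correlated with $u$. Hence estimating $v$ is hard too.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

We show that $\nu$ is within $o(1/N)$ of a law $\nu_V$ covered by Theorem~\ref{thm:tilt}. All estimates are uniform in $\nu$, so the rows may have different laws.

Choose a constant $s\ge2k+1$ such that $N(\theta R)^{s+1}\to0$. Write $a_j=\tilde a_j\theta^j$, so that $|\tilde a_j|\le r$, and expand
\[
\log\Big(1+\sum_{j=k}^s\tilde a_jt^jh_j(x)\Big)=\sum_{l\ge k}t^lp_l(x).
\]
Let $V=\sum_{l=k}^s\theta^lp_l$. For $|x|\le R$, the left side is analytic and bounded in the disk $|t|\le c/R$. At $t=\theta$ it therefore differs from $V(x)$ by $O((\theta R)^{s+1})$. The tail $\sum_{j>s}a_jh_j$ has $L^2(\gamma)$ norm $O(\theta^{s+1})$. By Cauchy--Schwarz, $\nu(|x|>R)=n^{-\omega(1)}$. Together these show that $\nu$ and $\nu_V$ are within $o(1/N)$ in total variation.

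For $l\le s$ we have $p_l=\tilde a_lh_l+q_l$. Here $q_l$ is a combination of products of at least two terms $\tilde a_jh_j$ whose orders sum to $l$. So $q_l=0$ for $l<2k$. In general $q_l$ has degree at most $l$, the parity of $l$, and coefficients $O(r^2)$. The constant term of $V$ does not affect $\nu_V$. Its other Hermite coefficients satisfy
\[
|c_j|\le Cr\theta^j\quad(j\ge k),\qquad |c_j|\le Cr^2\theta^{2k}\quad(2\le j<k),\qquad|c_1|\le Cr^2\theta^{2k+1}.
\]
Since $b\le1/2$, condition \eqref{eq:weak} gives
\begin{equation}\label{eq:small}
r^2\theta^{2j}\le n^{1-j/2-\delta}\qquad(k\le j\le j_*).
\end{equation}
This range contains $k$ and $k+1$. Using $Nr^2\theta^{2k}\le n^{k/2-\delta}$, we now check four cases.
\begin{itemize}
\item If $j>j_*$, then $Nc_j^2\le Cn^{k/2-\delta-b(j-k)}\le Cn^{-\delta}$.
\item If $k\le j\le j_*$, then $Nc_j^2\le Cn^{k/2-\delta}$, and $n^{j-1}c_j^2\le Cn^{j/2-\delta}$ by \eqref{eq:small}.
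\item If $2\le j<k$, then \eqref{eq:small} at order $k$ gives $Nc_j^2\le Cn^{1-2\delta}$ and $n^{j-1}c_j^2\le Cn^{j-k/2-\delta}\le Cn^{j/2-\delta}$.
\item If $j=1$, then \eqref{eq:small} at order $k+1$ gives $Nc_1^2\le C(Nr^2\theta^{2k})(r^2\theta^{2k+2})\le Cn^{1/2-2\delta}$.
\end{itemize}
Thus \eqref{eq:cond} holds with $\delta/2$ in place of $\delta$, and Theorem~\ref{thm:tilt} applies. \qed

\subsection{Proof of Theorem~\ref{thm:wide}, Part 2}

We apply Lemma~\ref{lem:clique} with $s=2$, $w=v$, $B=\{0,1,\dots,3n\}$, and
\[
\eta=\delta/8,\qquad m=\min\big(N,\lfloor\rho^{-2}n^{-\delta/2}\rfloor\big).
\]
The hypotheses give $\rho\le n^{-\delta}$ and $\rho N\ge n^\delta$. In particular, $m$ is polynomially related to $n$.

\subsubsection*{A Bernoulli--Gaussian spike}
Let $L=\lfloor N/m\rfloor$ and $p=\rho N/(KL)$. Then $p\le4\rho m^{1/2+\eta}\le4n^{-\delta/8}$. Assign disjoint, uniformly random sets $I_a\subseteq[N]$ of size $L$ to the vertices $a\in[m]$. Define an $N\times m$ matrix $A$ as follows. The entries $A_{ia}$ with $i\in I_a$ are independent with law $(1-p)\delta_0+p\,\cN(0,1/\rho)$, and all other entries are zero.

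The support of $v=A\one_S$ is uniform given its size, and its size is $\mathrm{Bin}(KL,p)$. By Lemma~\ref{lem:classical}, this law and $\mathrm{Bin}(N,\rho)$ are both close to the Poisson law with mean $\rho N$. So the law of $v$ is close to $\BG(\rho)^{\otimes N}$.

The bounds on $\rho$ give $\rho/L\ge\rho m/N\ge\frac12n^{-1/2+\delta/2}$. The columns of $A$ have disjoint supports. Hence, with high probability,
\[
\|A\|^2\le(L/\rho)\log^2n\le n^{1/2-\delta/3},\qquad N/2\le\|v\|^2\le2N.
\]
As $N\ge\sqrt n$, these bounds imply $\|v\|>m^c\|A\|$. If the bound on $\|A\|$ fails, the reduction outputs a sample from $\cQ$. Otherwise it applies \eqref{eq:linear} to a multiple of the map $T\mapsto ATA^\top$, whose norm is $\|A\|^2$. This produces
\[
\lambda vv^\top+W,\qquad\lambda=n^{-1/2+\delta/4},
\]
where $W$ has independent standard Gaussian entries.

\subsubsection*{Running the dynamics}
Fix a smooth compactly supported function $f$ with $f(x)=1/x$ on $[1/2,2]$. Define
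\[
\Psi(Y)=f(YY^\top/n),\qquad F(Y)=-\frac\beta{2n}\,v^\top\Psi(Y)v.
\]
The matrix $\Psi(Y)$ is the upper left block of $\phi(X)$, where $\phi(x)=f(x^2)$ and $X=n^{-1/2}\left(\begin{smallmatrix}0&Y\\Y^\top&0\end{smallmatrix}\right)$. Write $\phi(X)=\int\hat\phi(t)e^{itX}dt$, with $\hat\phi$ rapidly decaying. By Duhamel's formula, the first derivative of $e^{itX}$ in a symmetric direction $E$ has Frobenius norm at most $|t|\|E\|_F$. The second has operator norm at most $t^2\|E\|^2$. It follows that, everywhere,
\[
\|D\Psi(Y)[E]\|_F\le C\|E\|_F/\sqrt n,\qquad\|D^2\Psi(Y)[E,E]\|\le C\|E\|_F^2/n.
\]
Consequently $|F|\le CN$ and $\|\nabla^2F\|\le CN/n=o(1)$. Moreover, $\nabla F(Y)=J(Y)(\lambda vv^\top)$, where
\[
J(Y)=-\frac\beta{2n\lambda}\,D\Psi(Y)^*,\qquad\|J(Y)\|\le\frac C{\lambda\sqrt n}=Cn^{-\delta/4}.
\]
Let $\mathcal R_{A,\beta}$ finish by applying Lemma~\ref{lem:langevin}. Its output is close to $\cQ$ in the null case and close to $\pi_F$ in the planted case.

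\subsubsection*{Identifying the output}
It remains to show that $\pi_F$ is close to $\cP_v$, the law of Model~\ref{mod} given $v$, for some $\beta\in B$. Write $\Sigma=YY^\top$. Let $\pi'$ be the law $\cQ$ reweighted by $\exp(-\frac\beta2v^\top\Sigma^{-1}v)$.

This weight equals $e^F$ when the spectrum of $\Sigma/n$ lies in $[1/2,2]$, an event of $\cQ$-probability at least $1-e^{-cn}$. Both weights are at least $e^{-CN}$ on that event and at most $e^{CN}$ everywhere. Since $N=o(n)$, the laws $\pi_F$ and $\pi'$ are close.

Both $\pi'$ and $\cP_v$ are invariant under right multiplication by orthogonal matrices. So it suffices to compare the laws of $\Sigma$. Let $\mathcal W_n$ denote an $N\times N$ Wishart matrix with $n$ degrees of freedom. Under $\cP_v$ we have $\Sigma=vv^\top+\mathcal W_{n-1}$. By Lemma~\ref{lem:classical}, this is close to $vv^\top+\mathcal W_n$.

Choose coordinates in which $v=\sqrt a\,e_1$, and put $q=n-N+1$. For a Wishart matrix, the Schur complement $z=1/(\Sigma^{-1})_{11}$ is $\chi^2_q$ and is independent of all entries other than $\Sigma_{11}$. Adding $vv^\top$ changes only the law of $z$, and so does reweighting. The two resulting log-densities are, up to constants,
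\[
\ell_1(z)=\frac{q-2}2\log(z-a)-\frac z2,\qquad\ell_2(z)=\frac{q-2}2\log z-\frac z2-\frac{\beta a}{2z}.
\]
Both are concave. Let $z_0=a+q-2$, and choose $\beta\in B$ with $|\beta-z_0|\le1$. Then
\[
\ell_1'(z_0)=0,\qquad\ell_2'(z_0)=\frac{a(\beta-z_0)}{2z_0^2}=O(1/n).
\]
Since $a=o(n)$, both second derivatives equal $-(1+o(1))/(2n)$ for $|z-z_0|\le n^{2/3}$. Therefore $\ell_i(z_0+x\sqrt{2n})-\ell_i(z_0)\to-x^2/2$ for every $x$ and $i=1,2$. Concavity gives the envelope $Ce^{-|x|/3}$ for the exponentials of these functions. By dominated convergence, both laws of $(z-z_0)/\sqrt{2n}$ tend to $\gamma$ in total variation. Thus $\pi'$ is close to $\cP_v$, and Lemma~\ref{lem:clique} completes the proof. \qed

\appendix

\section{Additional Proofs}

\subsection{Proofs of the Corollaries}

Let $\alpha=1/(1+\sigma^2)$. If $\xi$ is subgaussian, its $\sigma$-noisy version has Hermite coefficients $a_j=\alpha^{j/2}\EE h_j(\xi)$. When these are square summable, the density is $\sum_ja_jh_j$, as one checks by comparing characteristic functions. We will also use the identity
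\begin{equation}\label{eq:exponent}
(1/2-b)j_*=\frac{2k+1}{2k+2}<1\qquad\text{for }b=\frac k{2k+2}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:bg}, part 2]
For $\xi\sim\BG(\rho)$ the odd coefficients vanish. For even $j$,
\[
\EE h_j(\xi)=\frac{(j-1)!!}{\sqrt{j!}}\Big((1-\rho)(-1)^{j/2}+\rho\,(1/\rho-1)^{j/2}\Big).
\]
This is zero for $j=2$ and at most $\rho^{1-j/2}$ in absolute value for $j\ge4$. So we may take $k=4$, $r=\rho$ and $\theta^2=1/(\rho\sigma^2)$ in Theorem~\ref{thm:general}. Condition \eqref{eq:weak} holds for $b=2/5$ by \eqref{eq:exponent}. Under the alternative hypothesis it holds because $(1/2-b)j_*=1/b-4b$ and $r^2\le n^{-1/b}$. Finally, $Nr^2\theta^8=N/(\rho\sigma^4)^2\le n^{2-2\delta}$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:fixed} and~\ref{cor:index}]
For a bounded variable $\xi$, Cram\'er's inequality $|h_j(x)|\le Ce^{x^2/4}$ gives $|\EE h_j(\xi)|\le C$. Take $r=1$ and $\theta=C/\sigma$. By \eqref{eq:exponent}, condition \eqref{eq:weak} holds with $b$ slightly below $k/(2k+2)$. Theorem~\ref{thm:general} gives the lower bound. Since $a_k^2$ has order $\sigma^{-2k}$, Proposition~\ref{prop:test} gives the upper bound.

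In the single-index model, condition on the labels. The variable $\langle y_i,u\rangle$ then has the $\sigma$-noisy version of the law of $\xi\sim\gamma$ conditioned on the value of $f(\xi)$. By Cauchy--Schwarz, these finitely many laws have bounded Hermite coefficients, and their coefficients of orders $1,\dots,k-1$ vanish. The same lower bound therefore holds for every sequence of label vectors, and hence on average. For the upper bound, use the rows with a label whose $k$th coefficient is nonzero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:equiv}}

Put $g=\epsilon h_k+g_1$ and $\zeta=\epsilon^4+\|g_1\|_{L^2(\gamma)}^2$. A Taylor expansion shows that the squared Hellinger distance between $\nu$ and $\nu_{\epsilon h_k}$ is $O(\zeta)+n^{-\omega(1)}=o(1/N)$. The first map is therefore given by Proposition~\ref{prop:samples}.

For the second map, draw independent uniform signs $e_i$. Replace row $i$ by a fresh Gaussian vector whenever $e_i=-1$. Let $[z]$ denote $z$ clipped to $[-R,R]$. Draw $z_i$ with density $1+e_i[z]/R$ relative to $\gamma$. Given the new row, with $x=\langle y_i,u\rangle$, the density of $z_i$ is
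\[
1+t\,[z],\qquad t=\frac{g(x)}{R(2+g(x))}.
\]
Let $t_0=\epsilon h_k(x)/(2R)$. The squared Hellinger distance from this law to $\cN(t_0,1)$ is at most $C((t-t_0)^2+t_0^4)+n^{-\omega(1)}$. This is trivial for $|t_0|>1$, and otherwise follows by expanding $e^{t_0z-t_0^2/2}$. Since $g\ge-1$,
\[
\Big|\frac g{2+g}-\frac g2\Big|\le\min(g^2,|g|)\le C(\epsilon^2h_k^2+|g_1|).
\]
So the expected squared distance is $O(\zeta)+n^{-\omega(1)}$. Up to total variation $o(1)$, we thus hold the new matrix $Y$ and the vector
\[
z=\frac\epsilon{2R}\,\Phi_k(Y)u^{\otimes k}+G,\qquad G\sim\cN(0,I_N)\text{ independent of }Y.
\]
With high probability at least $N/3$ rows are fresh. Apply Lemma~\ref{lem:chernoff} to these rows, truncated as in the proof of Proposition~\ref{prop:samples}. Since $N\ge n^{k+\delta}$, it shows that with high probability $\Phi_k^\top\Phi_k\succeq N/8$ on symmetric tensors. Now apply \eqref{eq:linear} to $z$, with $A$ equal to $\operatorname{sign}(\epsilon)\sqrt N/3$ times the pseudoinverse of $\Phi_k(Y)$. The result is $\lambda u^{\otimes k}+W$ with $\lambda=|\epsilon|\sqrt N/(6R)$. In the null case $g=0$, and the result is pure noise. \qed

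\section{Probability and Linear Algebra Tools}

\begin{lemma}[Convergence of the Langevin algorithm \cite{VW}]\label{lem:ula}
Let $\pi\propto e^{-U}$ on $\RR^d$, where $aI\preceq\nabla^2U\preceq LI$ and $a>0$. Let $X_{t+1}=X_t-h\nabla U(X_t)+\sqrt{2h}\,G_t$, with independent standard Gaussian vectors $G_t$ and $h\le a/(4L^2)$. Then
\[
\mathrm{KL}(X_t\,\|\,\pi)\le e^{-aht}\,\mathrm{KL}(X_0\,\|\,\pi)+8hdL^2/a.
\]
\end{lemma}

\begin{lemma}[Matrix Chernoff \cite{Tropp}]\label{lem:chernoff}
Let $Z$ be a sum of independent positive semidefinite $p\times p$ matrices, each of norm at most $L$. Suppose that $a_-I\preceq\EE Z\preceq a_+I$. Then, for $t\ge6a_+$,
\[
\mathbb P(\|Z\|\ge t)\le p\,2^{-t/L},\qquad\mathbb P(\lambda_{\min}(Z)\le a_-/2)\le p\,e^{-a_-/(8L)}.
\]
\end{lemma}

\begin{lemma}\label{lem:classical}
The law $\mathrm{Bin}(m,p)$ is within $p$ in total variation of the Poisson law with the same mean. If $N=o(n)$, then the $N\times N$ Wishart laws $\mathcal W_{n-1}$ and $\mathcal W_n$ are close.
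\end{lemma}

\begin{proof}
The first claim is from \cite{BaHa}. For the second, the Bartlett decompositions of the two matrices differ only in $N$ independent chi-square variables, each by one degree of freedom. Since $\mathrm{KL}(\chi^2_{j-1}\,\|\,\chi^2_j)=O(1/j)$, the total divergence is $O(N/n)$.
\end{proof}

\end{document}
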